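\documentclass{siamart190516}
\usepackage{amssymb,amsmath,amsfonts,cite}
\usepackage[algo2e,ruled,linesnumbered]{algorithm2e}

\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\order}{\mathcal{O}}
\newcommand{\sorder}{\widetilde{\mathcal{O}}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\diagm}{\operatorname{diag}}
\newcommand{\han}{\mathsf{Han}}
\newcommand{\van}{\mathsf{Van}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\crefname{algocf}{Algorithm}{Algorithms}
\newsiamremark{remark}{Remark}

\begin{document}
\title{On a small-block Lanczos method for all-pairs connectivity in directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\headers{Small-block Lanczos for all-pairs connectivity}{}
\maketitle

\begin{abstract}
Finding the connectivity of every pair of vertices in a directed graph with $n$ vertices and $m$ edges is expensive, even if the graph is sparse. The algorithm of Cheung, Lau and Leung from 2011 inverts a random matrix and takes time $\sorder(m^{\omega})$, where $\omega$ is the exponent of matrix multiplication. We show that the inversion can be avoided. We view the inverse as a large null space, split it by a diagonal perturbation into one small eigenspace per source vertex, and recover these eigenspaces together by a small-block Lanczos method. This gives all edge and vertex connectivities in time $m^{3-2/\omega+o(1)}$, which lowers the exponent from $9/4$ to $19/9$ for the current bound on $\omega$. All connectivities up to a threshold $k$ are obtained in time $\sorder(kmn+k^{\omega}n^{2})$. A second perturbation lets us list a minimum cut for every pair of connectivity below $k$ in time $\sorder(k^{3\omega+1}\min\{mn,n^{\omega}\})$. For $k=n^{o(1)}$, this matches the cost of transitive closure up to a factor $n^{o(1)}$ at every density, which answers a question of Abboud et al.\ in this range. Such a bound was known only for $k\le 2$, or for acyclic graphs and very slowly growing $k$. All algorithms are randomized and correct with high probability.
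\end{abstract}

\begin{keywords}
Directed graph, connectivity, minimum cut, Krylov subspace method, randomized algorithm
\end{keywords}
\begin{AMS}
05C40, 05C85, 65F50, 68W20
\end{AMS}

\section{Introduction}
We consider the task of determining, for all ordered pairs $(s,t)$ of vertices in a directed graph $G$, the largest number $\lambda(s,t)$ of edge-disjoint paths from $s$ to $t$. This number is also the size of a minimum cut, and it governs the fault tolerance of a network and the rate at which the network can multicast~\cite{ACLY}. Its counterpart for internally vertex-disjoint paths is denoted by $\nu(s,t)$. In the \emph{$k$-bounded} problem, one asks only for $\min\{k,\lambda(s,t)\}$ or $\min\{k,\nu(s,t)\}$. The case $k=1$ is transitive closure, which takes time $\sorder(\min\{mn,n^{\omega}\})$ for $n$ vertices and $m$ edges.

For undirected graphs, a Gomory--Hu tree represents all edge connectivities and can be built in almost linear time~\cite{ALPS}, and all vertex connectivities can be found in time $m^{2+o(1)}$~\cite{Trabelsi}. For directed graphs, one maximum flow computation~\cite{CKLPPS} per pair costs $n^{2}m^{1+o(1)}$. Cheung, Lau and Leung~\cite{CLL} obtained the bound $\sorder(m^{\omega})$ by expressing connectivities as ranks of blocks in the inverse of a random matrix. Akmal and Jin~\cite{AJ} compressed this matrix and solved the $k$-bounded problem in time $\sorder((kn)^{\omega})$ for edges and $\sorder(k^{2}n^{\omega})$ for vertices. Neither method returns cuts. More is known for acyclic graphs, where the $k$-bounded values cost $\sorder(k^{\omega-1}mn)$~\cite{CLL}, and the cuts cost $2^{\order(k^2)}mn$ or $(k\log n)^{4^k+o(k)}n^{\omega}$~\cite{AGIKPTUW}. For general directed graphs, both bounds for transitive closure have been matched only for $k=2$~\cite{GGIPU}. Abboud et al.~\cite{AGIKPTUW} asked how large $k$ can be before the problem becomes more expensive than transitive closure, and whether cuts can be reported as quickly as their values.

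The matrix $A\in\F^{N\times N}$ that needs to be inverted admits fast matrix-vector products, which makes Krylov subspace methods natural candidates. However, Wiedemann's method~\cite{Wiedemann} spends $\order(N)$ products on \emph{each} column of $A^{-1}$. To see what prevents the columns from sharing this work, consider
\begin{equation}\label{eq:intro}
B_0=\begin{bmatrix}A&I\\0&0\end{bmatrix},\qquad
\ker B_0=\operatorname{range}\begin{bmatrix}-A^{-1}\\ I\end{bmatrix}.
\end{equation}
The inverse is encoded in a null space of dimension $N$, and a Krylov subspace generated by $d$ vectors contains at most $d$ independent vectors from it. The block Krylov methods for sparse inversion in~\cite{EGGSV,CK} use very large blocks and do not reach quadratic cost.

The same obstacle is addressed by Kressner and Shao~\cite{KS} in numerical null space computations, building on work of Meyer, Musco and Musco~\cite{MMM} on low-rank approximation. They add a small random diagonal matrix, which splits the multiple zero eigenvalue. A Lanczos method with small block size then finds the whole perturbed null space.

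We carry this idea over to graph connectivity. Replacing the lower right block of $B_0$ by a diagonal matrix turns the null vectors into eigenvectors that contain columns of $(\sigma I-A)^{-1}$, where the shift $\sigma$ may change from column to column. We give each source vertex its own shift. Two aspects differ from the numerical setting. First, we work over a finite field, where no perturbation is small and the perturbed vectors approximate nothing. They are useful because the rank that determines $\lambda(s,t)$ involves only columns belonging to $s$, and with high probability it does not depend on their common shift. Second, the usual extraction of Ritz vectors is a dense matrix product, which would cost as much as the inversion. Since we choose the perturbed eigenvalues ourselves, we can replace it by multipoint evaluation of polynomials. \Cref{tab:results} summarizes the outcome.

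\begin{table}[htbp]
\centering\footnotesize
\caption{Running times for all-pairs edge connectivity in general directed graphs, for $k\ge3$. Every row can also be handled by $n^2$ maximum flow computations.}
\label{tab:results}
\begin{tabular}{|l|c|c|}
\hline
Output & Earlier work & This work\\ \hline
Values up to $k$ & $\sorder(\min\{m,kn\}^{\omega})$ \cite{CLL,AJ} & $\sorder(\min\{kmn+k^{\omega}n^2,\ k^{\omega-2}m^2\})$\\ \hline
All values & $\sorder(m^{\omega})$ \cite{CLL} & $m^{3-2/\omega+o(1)}$\\ \hline
Cuts of size below $k$ & $n^2$ maximum flows & $\sorder(k^{3\omega+1}\min\{mn,n^{\omega}\})$\\ \hline
A cut for every pair & $n^2$ maximum flows & $m^{3-2/(3\omega+3)+o(1)}$\\ \hline
\end{tabular}
\end{table}

\Cref{sec:pert} studies the effect of the diagonal perturbations. \Cref{lem:sep} shows that they separate the eigenvalues, and \cref{thm:rank} shows that they preserve the relation between ranks and disjoint paths.

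\Cref{sec:complexity} analyzes the small-block Lanczos method. \Cref{thm:lanczos} states that many shifted linear systems with unrelated right-hand sides can be solved with a linear number of matrix-vector products in total. This leads to \cref{thm:main} and to the first row of \cref{tab:results}. In particular, the bound $\sorder(k^{\omega-1}mn)$ for acyclic graphs extends to all directed graphs.

\Cref{sec:ext} treats vertex connectivity, removes the threshold $k$ (\cref{thm:all}), and shows how to report cuts (\cref{thm:cuts}). We stress that we do not reach time $m^{2+o(1)}$ without a threshold, and that reporting cuts costs us an additional factor polynomial in $k$.

\subsection{Assumptions and notation}
The graph $G=(V,E)$ has vertex set $V=\{1,\dots,n\}$, no loops and no isolated vertices, so $n\le 2m$. Parallel edges are allowed unless $G$ is called simple. We write $\deg v$ for the sum of the indegree and the outdegree of $v$. An \emph{$(s,t)$-cut} is a set of edges that meets every path from $s$ to $t$. Pairs $(s,t)$ always satisfy $s\ne t$, and thresholds are at most polynomial in $m$.

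All arithmetic is exact and takes place in $\F=\F_p$, for a prime $p$ of size $m^{\order(1)}$. The notation $\sorder(\cdot)$ hides powers of $\log m$. \emph{With high probability} means that the error probability can be made smaller than any fixed power of $1/m$. For index sets $\cI,\cJ$, the submatrix of $X$ with rows $\cJ$ and columns $\cI$ is $X[\cJ,\cI]$.

We fix $\omega\in(2,3]$ such that $d\times d$ matrices can be multiplied with $\order(d^{\omega})$ field operations, uniformly in $p$. By~\cite{OpenAI,Pass}, every $\omega>9/4$ is admissible. The following standard facts will be used.
\begin{itemize}
\item The inverse or a kernel basis of a $d\times d$ matrix costs $\order(d^{\omega})$ operations. The rank of a $d\times d'$ matrix with $d\le d'$ costs $\order(d^{\omega-1}d')$ operations~\cite{IMH}.
\item Multiplying two polynomials of degree at most $q$, or evaluating one at $q$ points, costs $\sorder(q)$ operations. The roots in $\F$ of such a polynomial can be found with high probability in $\sorder(q^2)$ operations~\cite[Chapters~8, 10 and~14]{GG}.
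\item A nonzero polynomial of total degree at most $q$ vanishes at a uniformly random point with probability at most $q/p$ (the Schwartz--Zippel lemma).
\end{itemize}

\subsection{Basic algorithm}\label{sec:basic}
To treat edge and vertex connectivity together, we give each vertex $v$ a capacity $c(v)\in\{1,\dots,k\}$ and set
\[
R_v=\{(v,1),\dots,(v,c(v))\},\qquad R=\bigcup_{v\in V}R_v,\qquad N=|R|.
\]
Let $\widehat G$ be the directed graph with node set $R\cup E$ in which each $e=(a,b)\in E$ receives an arc from every node of $R_a$ and sends an arc to every node of $R_b$. For $\cI,\cJ\subseteq R$, let $\kappa(\cI,\cJ)$ be the largest number of node-disjoint paths from $\cI$ to $\cJ$ in $\widehat G$, where a single node counts as a path. By Menger's theorem, this is the smallest size of a node set that meets all such paths. Projecting and lifting paths shows that $\kappa(R_s,R_t)$ is the largest number of edge-disjoint paths from $s$ to $t$ in $G$ such that each vertex $v$, including $s$ and $t$, lies on at most $c(v)$ of them.

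Assume that $p>m+N$. At each vertex, number the outgoing edges $1,2,\dots$ and, separately, the incoming edges. Let $o(e)$ and $\iota(e)$ be the numbers of $e$ at its tail and at its head. We define $T\in\F^{E\times R}$ and $H\in\F^{R\times E}$ by
\[
T[e,(a,i)]=\frac1{o(e)+i},\qquad H[(b,i),e]=\frac1{\iota(e)+i}\qquad\text{for }e=(a,b),
\]
with all other entries zero. Up to permutations, both matrices are block diagonal with one block per vertex. Each block is a Cauchy matrix, so all its square submatrices are invertible. Each block is also a Hankel matrix, so it can be applied to a vector by one polynomial multiplication. Our network matrix and its resolvent are
\begin{equation}\label{eq:defA}
A=HZT+D,\qquad X(\sigma)=(\sigma I-A)^{-1},
\end{equation}
where $Z\in\F^{E\times E}$ and $D\in\F^{R\times R}$ are diagonal with independent, uniformly random diagonal entries. The factorization through $c(v)$ states per vertex is due to Akmal and Jin~\cite{AJ}, who use unstructured random blocks. With our choice, a product of $A$ with a vector costs $\sorder(m+N)$ operations.

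Given shifts $\sigma_1,\dots,\sigma_q$ and right-hand sides $Y_1,\dots,Y_q\in\F^{N\times d}$, the perturbed version of~\eqref{eq:intro} is
\begin{equation}\label{eq:defB}
B=\begin{bmatrix}A&Y\\0&\Sigma\end{bmatrix},\qquad Y=[Y_1,\dots,Y_q],\qquad \Sigma=\diagm(\sigma_1I_d,\dots,\sigma_qI_d).
\end{equation}
If the shifts are distinct and none is an eigenvalue of $A$, then
\begin{equation}\label{eq:eigsp}
\ker(\sigma_jI-B)=\operatorname{range}\begin{bmatrix}X(\sigma_j)Y_j\\ \mathbf e_j\otimes I_d\end{bmatrix},
\end{equation}
where $\mathbf e_j$ is the $j$th unit vector. \Cref{algo} uses the number of a source vertex as its shift and groups sources of similar capacity.

\begin{algorithm2e}[htbp]
\caption{Small-block Lanczos for all-pairs connectivity}\label{algo}
\KwIn{Directed graph $G$. Capacities $c:V\to\{1,\dots,k\}$. Prime $p>m+N$.}
\KwOut{The numbers $\kappa(R_s,R_t)$ for all pairs $(s,t)$.}
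Draw $Z$ and $D$, which define $A$ through~\eqref{eq:defA}\;
\ForEach{nonempty class $\{s_1,\dots,s_q\}=\{s:2^{i-1}<c(s)\le2^i\}$, $i\ge0$,}{
Set $d=\max_jc(s_j)$ and $\sigma_j=s_j$\;
Let $Y_j$ be $I[R,R_{s_j}]$, padded with zero columns to width $d$\;
Apply the Lanczos method of \cref{thm:lanczos} with block size $d$ to the matrix~\eqref{eq:defB}, obtaining $X(s_j)[R,R_{s_j}]$ for $j=1,\dots,q$\;
}
\Return{$\rk X(s)[R_t,R_s]$ for all pairs $(s,t)$}\;
\end{algorithm2e}

\section{Perturbation analysis}\label{sec:pert}
The matrix $B$ carries two diagonal perturbations, $D$ and $\Sigma$. We show that they bound all eigenvalue multiplicities by $d$ and leave the relevant ranks intact.

\subsection{Perturbation and separation of eigenvalues}
The following lemma takes the place of the eigenvalue repulsion bounds in~\cite{KS,MMM}. In exact arithmetic, it suffices that eigenvalues are distinct.

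\begin{lemma}\label{lem:sep}
Let $A_0\in\F^{N\times N}$, and let $D$ be a uniformly random diagonal matrix. With probability at least $1-(N^2+nN)/p$, the matrix $A_0+D$ has $N$ distinct eigenvalues in the algebraic closure $\overline\F$, none of which lies in $\{1,\dots,n\}$.
\end{lemma}
\begin{proof}
The discriminant of the characteristic polynomial is homogeneous of degree $N(N-1)$ in the entries of a matrix. Evaluated at $A_0+D$, it is therefore a polynomial in the entries of $D$ whose part of highest degree is $\prod_{i<j}(D_{ii}-D_{jj})^2\ne0$. For each $\sigma\in\{1,\dots,n\}$, the polynomial $\det(\sigma I-A_0-D)$ has degree $N$ and contains the monomial $\pm\prod_iD_{ii}$. The claim follows from the Schwartz--Zippel lemma, applied to the product of these $n+1$ polynomials.
\end{proof}

\subsection{Perturbation and ranks of resolvent blocks}
The relation between generic ranks and disjoint paths goes back to Mason~\cite{Mason} and Lindstr\"om~\cite{Lindstrom}, and it underlies~\cite{CLL,AJ}. We prove the version needed here, in which $H$ and $T$ are fixed and the shift is arbitrary.

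\begin{theorem}\label{thm:rank}
Fix $\sigma\in\F$ and $\cI,\cJ\subseteq R$, and let $A$ be as in~\eqref{eq:defA}. With probability at least $1-2N/p$, the matrix $\sigma I-A$ is invertible and
\[
\rk X(\sigma)[\cJ,\cI]=\kappa(\cI,\cJ).
\]
\end{theorem}
\begin{proof}
As in the proof of \cref{lem:sep}, the matrix $\sigma I-A$ is singular with probability at most $N/p$. We first show that the rank is at most $\kappa(\cI,\cJ)$ whenever it is invertible. In this case,
\[
\widehat A=\begin{bmatrix}\sigma I-D&-H\\-ZT&I\end{bmatrix}
\]
is invertible and $\widehat A^{-1}[R,R]=X(\sigma)$, because $\sigma I-A$ is the Schur complement of the identity block. The matrix $\widehat A$ is indexed by the nodes of $\widehat G$, and an off-diagonal entry $\widehat A[y,x]$ vanishes unless there is an arc from $x$ to $y$.

Let $\cS$ be a set of $\kappa(\cI,\cJ)$ nodes that meets every path from $\cI$ to $\cJ$, and let $\cU$ be the set of nodes reachable from $\cI\setminus\cS$ in $\widehat G-\cS$. Then $\cI\subseteq\cU\cup\cS$ and $\cJ\cap\cU=\emptyset$. Writing $\F^{\cU}$ for the vectors supported on $\cU$, we also have $\widehat A\,\F^{\cU}\subseteq\F^{\cU\cup\cS}$. Hence the space $\widehat A^{-1}\F^{\cU\cup\cS}$, which has dimension $|\cU|+|\cS|$, contains $\F^{\cU}$ as well as the columns of $\widehat A^{-1}$ indexed by $\cI$. Restriction to the coordinates in $\cJ$ annihilates $\F^{\cU}$, and so $\rk X(\sigma)[\cJ,\cI]\le|\cS|$.

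For the reverse inequality, fix $\kappa(\cI,\cJ)$ node-disjoint paths from $\cI$ to $\cJ$. Let $\cI_0$ and $\cJ_0$ be their sets of first and last nodes, and let $R'\subseteq R$ and $E'\subseteq E$ be the nodes they use. Jacobi's identity gives
\[
\det X(\sigma)[\cJ_0,\cI_0]=\pm\frac{f}{\det(\sigma I-A)},\qquad f=\det\big((\sigma I-A)[R\setminus\cI_0,R\setminus\cJ_0]\big).
\]
Here $f$ is a polynomial of degree at most $N$ in the entries of $Z$ and $D$. By the Schwartz--Zippel lemma, it remains to show that $f$ is not the zero polynomial.

The coefficient of $\prod_{r\in R\setminus R'}D_{rr}$ in $f$ is $\pm\det\big((\sigma I-A)[R'\setminus\cI_0,R'\setminus\cJ_0]\big)$. Substitute $D_{rr}=\sigma$ for $r\in R'$, $Z_{ee}=1$ for $e\in E'$, and $Z_{ee}=0$ otherwise. The coefficient becomes
\[
\pm\det\big(H[R'\setminus\cI_0,E']\;T[E',R'\setminus\cJ_0]\big).
\]
Sending $e=(a,b)\in E'$ to its successor on its path, which lies in $R_b$, is a bijection from $E'$ to $R'\setminus\cI_0$. Up to permutations, the first factor is therefore block diagonal with \emph{square} Cauchy blocks, and thus invertible. The same argument with predecessors applies to the second factor. Hence $f\neq0$.
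\end{proof}

\section{Complexity analysis}\label{sec:complexity}
We first show how to compute all the eigenspaces~\eqref{eq:eigsp} from one block Krylov subspace, and then apply this to \cref{algo}.

\subsection{Small-block Lanczos for shifted linear systems}
The next theorem does not depend on the origin of $A$. The link between Krylov subspaces, shifted systems and Sylvester equations is classical; see, for example, Datta and Saad~\cite{DS}, who treat right-hand sides of rank one. Here $Y$ may have full rank, while the block size is only $d$.

\begin{theorem}\label{thm:lanczos}
Let $A\in\F^{N\times N}$ have $N$ distinct eigenvalues in $\overline\F$, and let $\sigma_1,\dots,\sigma_q$ be distinct nonzero elements of $\F$ that are not eigenvalues of $A$. Let $Y=[Y_1,\dots,Y_q]$ with $Y_j\in\F^{N\times d}$, and set
\[
\ell=\lceil N/d\rceil+q,\qquad M=d\ell.
\]
There is a randomized algorithm that returns $(\sigma_jI-A)^{-1}Y_j$ for all $j$ with probability at least $1-2M^2/p$. It uses at most $3M$ matrix-vector products with each of $A$ and $Y$, and $\sorder(d^{\omega-2}M^2)$ further field operations.
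\end{theorem}

\noindent Grouping columns as in \cref{algo} gives the form in which the theorem will be used.

\begin{corollary}\label{cor:columns}
Let $n<p$, and let $A\in\F^{N\times N}$ have $N$ distinct eigenvalues, none in $\{1,\dots,n\}$. Let $R_1,\dots,R_n$ partition its index set $R$ into nonempty sets of size at most $k$. With probability at least $1-32N^3/p$, all matrices $(sI-A)^{-1}[R,R_s]$, $s=1,\dots,n$, can be computed using $\order(N\log 2k)$ matrix-vector products with $A$ and $\sorder(k^{\omega-2}N^2)$ further field operations.
\end{corollary}
\begin{proof}
Consider a class $\{s_1,\dots,s_q\}=\{s:2^{i-1}<|R_s|\le 2^i\}$ with $d=\max_j|R_{s_j}|$. Since $d<2|R_{s_j}|$ for all $j$, we have $dq\le2N$ and $M\le N+d+dq\le4N$. Each column of $Y$ is a unit vector or zero, so a product with $Y$ costs $\order(N)$ operations. The number of nonempty classes is $\order(\log2k)$ and at most $N$. Apply \cref{thm:lanczos} to each of them.
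\end{proof}

We now turn to the proof of \cref{thm:lanczos}. Append fewer than $d$ zero rows and columns to $A$, and zero rows to $Y$, so that the matrix $B$ in~\eqref{eq:defB} has order $M$. This only appends zero rows to the solutions. The padded $A$ is diagonalizable over $\overline\F$, and zero has multiplicity at most $d$ as its eigenvalue. Since $A$ and $\Sigma$ have disjoint spectra,
\begin{equation}\label{eq:mult}
\text{$B$ is diagonalizable over $\overline\F$, with all multiplicities at most $d$.}
\end{equation}
Draw $\Omega,\Psi\in\F^{M\times d}$ independently and uniformly. For a polynomial $P(x)=\sum_iP_{[i]}x^i$ with $d\times d$ coefficients, write $P(B)\circ\Omega=\sum_iB^i\Omega P_{[i]}$. We call $P$ monic if its leading coefficient is $I_d$.

The proof has two parts. In \cref{sec:part1}, we show that, with the stated probability, we can compute a monic $P$ of degree $\ell$ such that
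\begin{equation}\label{eq:part1}
P(B)\circ\Omega=0\quad\text{and}\quad K_\ell=[\Omega,B\Omega,\dots,B^{\ell-1}\Omega]\text{ is invertible.}
\end{equation}
In \cref{sec:part2}, we obtain the solutions from~\eqref{eq:part1}.

\subsubsection{The Lanczos recurrence. Proof of~\eqref{eq:part1}}\label{sec:part1}
As is usual over finite fields~\cite{Coppersmith,Kaltofen}, we work with the moments $h_i=\Psi^{\T}B^i\Omega$ and exclude breakdown by exhibiting one good choice of starting blocks.

\begin{lemma}\label{lem:breakdown}
Under~\eqref{eq:mult}, the block Hankel matrices $\han_j=[h_{i+i'}]_{0\le i,i'<j}$, $j=1,\dots,\ell$, are all invertible with probability at least $1-2M^2/p$.
\end{lemma}
\begin{proof}
List the $M=d\ell$ eigenvalues of $B$ so that equal ones are consecutive, and distribute them cyclically among $d$ groups. By~\eqref{eq:mult}, group $a$ consists of $\ell$ distinct values $\theta_{a,1},\dots,\theta_{a,\ell}$. Write $B=S\Theta S^{-1}$ with $\Theta$ diagonal.

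Fix $j$. Let the $a$th column of $J\in\F^{M\times d}$ be the indicator vector of the positions of $\theta_{a,1},\dots,\theta_{a,j}$ in $\Theta$. For $\Omega=SJ$ and $\Psi^{\T}=J^{\T}S^{-1}$, the moment $h_i$ is diagonal with entries $\sum_{l\le j}\theta_{a,l}^i$. After permuting rows and columns, $\han_j$ is the direct sum of the matrices $\van_a^{\T}\van_a$, where $\van_a$ is the invertible $j\times j$ Vandermonde matrix with nodes $\theta_{a,1},\dots,\theta_{a,j}$.

Thus $\det\han_j$ is a nonzero polynomial of degree $2dj$ in the entries of $\Omega$ and $\Psi$. The claim follows from $\sum_{j\le\ell}2dj\le2M^2$.
\end{proof}

Assume that all $\han_j$ are invertible. We construct monic polynomials $P_j$ of degree $j=0,\dots,\ell$ for which
\begin{equation}\label{eq:orth}
\mu_{j,l}:=\sum_{i=0}^jh_{l+i}(P_j)_{[i]}=\Psi^{\T}B^l\big(P_j(B)\circ\Omega\big)\quad\text{vanishes for }0\le l<j.
\end{equation}
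Start with $P_0=I_d$, and suppose that $P_0,\dots,P_j$ are available for some $j<\ell$. The stacked coefficients of $P_j$ form a matrix of rank $d$. Its product with $\han_{j+1}$ has $\mu_{j,j}$ as its only nonzero block, so $\mu_{j,j}$ is invertible. Omitting terms with index $-1$, define
\begin{gather*}
\beta_j=\mu_{j-1,j-1}^{-1}\mu_{j,j},\qquad \alpha_j=\mu_{j,j}^{-1}(\mu_{j,j+1}-\mu_{j-1,j}\beta_j),\\
P_{j+1}=xP_j-P_j\alpha_j-P_{j-1}\beta_j.
\end{gather*}
Then $\mu_{j+1,l}=\mu_{j,l+1}-\mu_{j,l}\alpha_j-\mu_{j-1,l}\beta_j$. For $l<j-1$ all three terms vanish. For $l=j-1$ and $l=j$ the sum vanishes by the choice of $\beta_j$ and $\alpha_j$. This proves~\eqref{eq:orth} by induction.

Let $L_\ell$ be the $M\times M$ matrix with block rows $\Psi^{\T}B^l$, $0\le l<\ell$. Because $\han_\ell=L_\ell K_\ell$, both factors are invertible. For $P=P_\ell$, relation~\eqref{eq:orth} reads $L_\ell(P(B)\circ\Omega)=0$, and~\eqref{eq:part1} follows.

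The recurrence needs only $h_0,\dots,h_{2\ell-1}$. These require fewer than $2M$ matrix-vector products with $B$ and $2\ell$ multiplications by $\Psi^{\T}$, each of cost $\order(\ell d^{\omega})$. Each of the $\ell$ steps of the recurrence also costs $\order(\ell d^{\omega})$. Apart from the products with $B$, the total is $\order(\ell^2d^{\omega})=\order(d^{\omega-2}M^2)$.

\subsubsection{Extraction of the eigenspaces. Proof of \cref{thm:lanczos}}\label{sec:part2}
Let $F_j=[0,\ \mathbf e_j^{\T}\otimes I_d]\in\F^{d\times M}$, so that $F_jB=\sigma_jF_j$. The matrix
\[
F_jK_\ell=[F_j\Omega,\ \sigma_jF_j\Omega,\ \dots,\ \sigma_j^{\ell-1}F_j\Omega]
\]
has rank $d$ by~\eqref{eq:part1}, and hence $F_j\Omega$ is invertible. Since $0=F_j(P(B)\circ\Omega)=F_j\Omega\,P(\sigma_j)$, we obtain $P(\sigma_j)=0$ for every $j$. Consequently,
\[
P=\pi Q,\qquad \pi(x)=\prod_{j=1}^q(x-\sigma_j)=\sum_{i=0}^q\pi_{[i]}x^i,
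\]
where $Q$ is monic of degree $\ell-q$. With $\pi_j(x)=\pi(x)/(x-\sigma_j)$, set
\[
U=Q(B)\circ\Omega,\qquad W_j=\pi_j(B)U=(\pi_jQ)(B)\circ\Omega.
\]
Then $(B-\sigma_jI)W_j=P(B)\circ\Omega=0$. Moreover, $W_j$ is the product of $K_\ell$ with the stacked coefficients of $\pi_jQ$, which is monic of degree $\ell-1$. Thus $W_j$ has rank $d$ and spans the eigenspace~\eqref{eq:eigsp}. It follows that $F_jW_j$ is invertible and that the upper block of $W_j(F_jW_j)^{-1}$ is $(\sigma_jI-A)^{-1}Y_j$.

It remains to compute all $W_j$ together. Define
\[
U_0=U,\qquad U_i=BU_{i-1}+\pi_{[q-i]}U,\quad i=1,\dots,q-1.
\]
Substituting $x=\sigma_j$ and then $y=B$ into the polynomial identity
\[
\frac{\pi(y)-\pi(x)}{y-x}=\sum_{i=0}^{q-1}x^{q-1-i}\big(y^i+\pi_{[q-1]}y^{i-1}+\dots+\pi_{[q-i]}\big)
\]
shows that $W_j=\sum_{i<q}\sigma_j^{q-1-i}U_i$. Therefore $W_1,\dots,W_q$ are obtained by evaluating $Md$ scalar polynomials of degree less than $q$ at the $q$ shifts. This costs $\sorder(Mdq)\le\sorder(M^2)$ operations.

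Dividing $P$ by $\pi$ costs $\order(d^2\ell^2)=\order(M^2)$ operations. Horner's scheme for $U$ and the recurrence for the $U_i$ together need $d(\ell-1)<M$ matrix-vector products with $B$. Their remaining operations and the $q$ normalizations cost $\order(\ell^2d^{\omega})$. Finally, a product with $B$ consists of one product with $A$, one with $Y$, and $\order(M)$ further operations. Together with \cref{sec:part1}, this proves \cref{thm:lanczos}.

\subsection{Complexity of \cref{algo}}
\Cref{lem:sep}, \cref{thm:rank} and \cref{cor:columns} now yield our main result on \cref{algo}.

\begin{theorem}\label{thm:main}
Let $c:V\to\{1,\dots,k\}$ and $N=\sum_vc(v)$. With probability at least $1-36N^3/p$, \cref{algo} returns $\kappa(R_s,R_t)$ for all pairs $(s,t)$. Its running time is
\[
\sorder(Nm+k^{\omega-2}N^2).
\]
\end{theorem}
\begin{proof}
Recall that $n\le N$. By \cref{lem:sep}, applied for fixed $Z$, the hypothesis of \cref{cor:columns} fails with probability at most $2N^2/p$. If it holds, the Lanczos runs fail with probability at most $32N^3/p$. By \cref{thm:rank} with $\sigma=s$, some pair violates $\rk X(s)[R_t,R_s]=\kappa(R_s,R_t)$ with probability at most $2n^2N/p$. These bounds sum to at most $36N^3/p$.

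A product with $A$ costs $\sorder(m+N)$, so the Lanczos runs stay within the stated time. The rank for $(s,t)$ costs $\order(k^{\omega-2}c(s)c(t))$ operations, and the sum over all pairs is $\order(k^{\omega-2}N^2)$.
\end{proof}

\begin{corollary}\label{cor:edge}
With high probability, $\min\{k,\lambda(s,t)\}$ can be computed for all pairs in time
\begin{equation}\label{eq:bounded}
\sorder\big(\min\{kmn+k^{\omega}n^2,\ k^{\omega-1}mn,\ k^{\omega-2}m^2\}\big).
\end{equation}
\end{corollary}
\begin{proof}
Choose $c(v)=\min\{k,\deg v\}$. Every family of at most $k$ edge-disjoint paths from $s$ to $t$ respects these capacities, and $c(s)\le k$. Hence $\kappa(R_s,R_t)=\min\{k,\lambda(s,t)\}$. The three bounds follow from \cref{thm:main} together with $N\le kn$ and $N\le2m$.
\end{proof}

For graphs of bounded degree, \cref{cor:edge} gives all connectivities in time $\sorder(n^2)$, which is the size of the output up to logarithmic factors. This holds already with $\omega=3$, that is, without fast matrix multiplication.

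\section{Extensions}\label{sec:ext}
We now derive the remaining rows of \cref{tab:results} and their analogues for vertex connectivity.

\subsection{Vertex connectivity}
The use of closed neighborhoods in the following reduction is taken from~\cite{AJ}.

\begin{corollary}\label{cor:vertex}
If $G$ is simple, then $\min\{k,\nu(s,t)\}$ can be computed for all pairs in time~\eqref{eq:bounded}, with high probability.
\end{corollary}
\begin{proof}
Let $\Gamma^+(v)$ consist of $v$ and its out-neighbors, and let $\Gamma^-(v)$ consist of $v$ and its in-neighbors. Fix a pair $(s,t)$, and set $\chi=1$ if $(s,t)\in E$ and $\chi=0$ otherwise. We claim that the largest number $\nu^*$ of vertex-disjoint paths from $\Gamma^+(s)$ to $\Gamma^-(t)$ is $\nu(s,t)+\chi$.

Take $\nu(s,t)$ internally disjoint paths from $s$ to $t$. If $\chi=1$, the edge $(s,t)$ is among them, and we replace it by the two one-vertex paths $s$ and $t$. Removing the endpoints from all other paths gives $\nu^*\ge\nu(s,t)+\chi$. Conversely, Menger's theorem provides a set of $\nu(s,t)-\chi$ vertices, different from $s$ and $t$, that meets every path from $s$ to $t$ other than the edge $(s,t)$. After adding $s$ and $t$ if $\chi=1$, this set meets every path from $\Gamma^+(s)$ to $\Gamma^-(t)$. This proves the claim.

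Give each vertex of $G$ capacity one. For each $v$, add vertices $v^+$ and $v^-$ of capacity $1+\min\{k,\deg v\}$, with edges from $v^+$ to $\Gamma^+(v)$ and from $\Gamma^-(v)$ to $v^-$. The new graph has $\order(m)$ edges and $N=\order(\min\{kn,m\})$. Since $\nu^*\le1+\min\{\deg s,\deg t\}$, it satisfies
\[
\kappa(R_{s^+},R_{t^-})=\min\{k+1,\nu(s,t)+\chi\}.
\]
This number determines $\min\{k,\nu(s,t)\}$, and \cref{thm:main} computes it.
\end{proof}

\subsection{Connectivity without a threshold}
Only pairs of vertices of large degree can have large connectivity. We treat them separately, as is common for undirected graphs~\cite{Trabelsi}. For this we use the result of~\cite{CKLPPS} that a maximum flow and a minimum cut in a directed graph with $m$ edges and unit capacities can be computed in time $m^{1+o(1)}$, with high probability.

\begin{theorem}\label{thm:all}
With high probability, $\lambda(s,t)$ can be computed for all pairs in time $m^{3-2/\omega+o(1)}$. The same holds for $\nu(s,t)$ if $G$ is simple.
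\end{theorem}
\begin{proof}
Apply \cref{cor:edge} or \cref{cor:vertex} with $k=\lceil m^{1/\omega}\rceil$, at cost $\sorder(k^{\omega-2}m^2)=\sorder(m^{3-2/\omega})$. This determines the connectivity of a pair unless both vertices have degree at least $k$. There are at most $2m/k$ such vertices. One maximum flow computation for each pair of them costs $(2m/k)^2m^{1+o(1)}=m^{3-2/\omega+o(1)}$ in total.
\end{proof}

\begin{remark}
We have $3-2/\omega<\omega$ for every $\omega>2$. As $\omega$ approaches $9/4$, the exponent approaches $19/9<2.112$. With classical matrix multiplication it is $7/3$, compared with $3$ for~\cite{CLL}.

One could also combine the degree splitting with an existing method for sparse inversion. The method of~\cite{EGGSV} leads to the exponent $3-1/(\omega-1)$, which exceeds ours for every $\omega>2$ and equals $2.2$ at $\omega=9/4$. Its refinement in~\cite{CK} balances $3-\beta$ against the rectangular exponent $\omega(1,\beta,1)$. With Uzna\'nski's bound $\omega(1,\beta,1)\le1+\beta+1/(4\beta)$ for $1/2\le\beta\le1$, as stated in~\cite{diGravina}, this gives an exponent above $2.146$.
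\end{remark}

\subsection{Reporting minimum cuts}
A rank gives the size of a minimum cut but not its edges. Once more the difficulty is a multiplicity, since a pair may have many minimum cuts. We remove it by a small random perturbation of the edge capacities. We then label the edges by distinct eigenvalues and read off the cut from a single Krylov sequence.

\begin{theorem}\label{thm:cuts}
Let $G$ be simple. With high probability, a minimum $(s,t)$-cut can be listed for every pair with $\lambda(s,t)<k$ in total time
\[
\sorder\big(k^{3\omega+1}\min\{mn,n^{\omega}\}\big).
\]
A minimum cut for every pair can be listed in total time $m^{3-2/(3\omega+3)+o(1)}$.
\end{theorem}

For $\omega$ close to $9/4$, the second bound is $\order(m^{2.8})$. The proof uses two lemmas. The first is a variant of the isolation lemma~\cite{MVV} for small sets, and its proof follows Ta-Shma~\cite{TaShma}.

\begin{lemma}\label{lem:iso}
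Let $\mathcal F$ be a nonempty family of $\lambda$-element subsets of $E$, and let $0<\eta<1$. Let $r_e$, $e\in E$, be independent with $\Pr(r_e=j)=\eta(1-\eta)^j$ for $j\ge0$. With probability at least $(1-\eta)^{\lambda}$, exactly one $C\in\mathcal F$ maximizes $\sum_{e\in C}r_e$.
\end{lemma}
\begin{proof}
For every vector $r$, fix a maximizer $C(r)$, and let $\phi(r)$ be obtained by increasing $r_e$ by one for all $e\in C(r)$. Then $C(r)$ is the only maximizer for $\phi(r)$. In particular, $\phi(r)$ determines $C(r)$ and $r$, so $\phi$ is injective. The probability of $\phi(r)$ is $(1-\eta)^{\lambda}$ times that of $r$. Summing over $r$ proves the claim.
\end{proof}

For positive integer weights $w_e$, let $G_w$ be obtained from $G$ by replacing each edge $e$ with $w_e$ parallel copies. The second lemma identifies the edges common to all cuts of minimum weight. We abbreviate the node $(a,1)\in R_a$ by $a^\circ$.

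\begin{lemma}\label{lem:support}
Let $w^*$ be the minimum weight of an $(s,t)$-cut in $G$. Define $\kappa$ with respect to $G_w$ and a constant vertex capacity $\hat k>w^*$. Then $\kappa(R_s,R_t)=w^*$. An edge $e=(a,b)$ of $G$ belongs to every $(s,t)$-cut of weight $w^*$ if and only if
\begin{equation}\label{eq:support}
\kappa(R_s,R_t\cup\{a^\circ\})>w^*\quad\text{and}\quad\kappa(R_s\cup\{b^\circ\},R_t)>w^*.
\end{equation}
\end{lemma}
\begin{proof}
For a cut $C$, let $\cS(C)$ be the set of all copies of its edges, regarded as nodes of $\widehat{G_w}$. It meets every path from $R_s$ to $R_t$. Conversely, let $\cS$ be any node set with this property and $|\cS|\le w^*$. Because $\hat k>w^*$, each $R_v$ has a node outside $\cS$. Let $C$ consist of the edges all of whose copies lie in $\cS$. A path from $s$ to $t$ in $G-C$ would lift to a path avoiding $\cS$, so $C$ is a cut. Its weight is at most $|\cS|$. Hence $C$ has weight $w^*$ and $\cS=\cS(C)$.

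By Menger's theorem, $\kappa(R_s,R_t)=w^*$. Moreover, the first inequality in~\eqref{eq:support} holds if and only if none of these sets $\cS(C)$ meets all paths from $R_s$ to $a^\circ$. This means that $s$ reaches $a$ in $G-C$ for every cut $C$ of weight $w^*$. Likewise, the second inequality means that $b$ reaches $t$ in $G-C$ for every such $C$.

Fix such a cut $C$. If $e\in C$, minimality provides a path from $s$ to $t$ that meets $C$ only in $e$, so both reachability statements hold. If $e\notin C$, they cannot both hold, because $s$ would then reach $t$ in $G-C$.
\end{proof}

\begin{proof}[Proof of \cref{thm:cuts}]
First compute all values $\min\{k,\lambda(s,t)\}$. This can be done by \cref{cor:edge}, or in time $\sorder((kn)^{\omega})$ by~\cite{AJ}. Pairs with $\lambda(s,t)=0$ receive the empty cut. For the other pairs, we perform $\order(\log m)$ independent rounds of the following procedure.

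\emph{Perturbing the capacities.} Set
\[
\eta=\frac1{4k},\qquad\rho=\lceil4k\ln(4m)\rceil,\qquad L=k\rho,\qquad\hat k=kL.
\]
Draw $r$ as in \cref{lem:iso}, and abandon the round if some $r_e$ reaches $\rho$. This happens with probability at most $m(1-\eta)^{\rho}\le1/4$. Otherwise, put $w_e=L-r_e$.

Consider a pair with $1\le\lambda=\lambda(s,t)<k$. A cut with $\lambda$ edges has weight at most $\lambda L<\hat k$. A cut with more edges has weight greater than $(\lambda+1)(L-\rho)\ge\lambda L$. Thus the cuts of minimum weight are the minimum cuts that maximize $\sum_{e\in C}r_e$. Let $C_{st}$ be their intersection. Then $|C_{st}|\le\lambda$, and equality holds exactly when there is only one such cut. Since $(1-\eta)^{\lambda}\ge3/4$, \cref{lem:iso} shows that, with probability at least $1/2$, the round is not abandoned and $|C_{st}|=\lambda$.

\emph{A vector supported on $C_{st}$.} Draw two independent matrices $A,A'$ of the form~\eqref{eq:defA} for $G_w$ with $c\equiv\hat k$. They are shared by all pairs. For the pair under consideration, write $X=(sI-A)^{-1}$ and $X'=(sI-A')^{-1}$. Choose $u$ uniformly from the kernel of $X[R_t,R_s]$ and $v$ uniformly from the kernel of $X'[R_t,R_s]^{\T}$. For $e=(a,b)\in E$, define
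\[
\gamma_e=\big(v^{\T}X'[R_t,b^\circ]\big)\big(X[a^\circ,R_s]\,u\big).
\]
The second factor vanishes if appending the row $X[a^\circ,R_s]$ to $X[R_t,R_s]$ leaves the rank unchanged. Otherwise, it is nonzero with probability $1-1/p$. The analogous statement with columns holds for the first factor. Apply \cref{thm:rank} to the $\order(n^3)$ submatrices involved. By \cref{lem:support}, with high probability and for all pairs,
\begin{equation}\label{eq:gamma}
\gamma_e\ne0\quad\text{if and only if}\quad e\in C_{st}.
\end{equation}

\emph{Recovering the support.} Label the edges of $G$ by distinct elements $\theta_e\in\{1,\dots,m\}$. For $0\le j<2k$, set
\[
\Delta_j=\sum_{e=(a,b)\in E}\theta_e^j\,\mathbf e_{b^\circ}\mathbf e_{a^\circ}^{\T},\qquad
A^{(j)}=\begin{bmatrix}A&0\\ \Delta_j&A'\end{bmatrix}.
\]
These matrices do not depend on the pair, and
\[
(sI-A^{(j)})^{-1}=\begin{bmatrix}X&0\\X'\Delta_jX&X'\end{bmatrix}.
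\]
From the columns of this inverse indexed by the two copies of $R_s$, we obtain $u$, $v$ and
\[
g_j=v^{\T}(X'\Delta_jX)[R_t,R_s]\,u=\sum_{e\in C_{st}}\gamma_e\theta_e^j.
\]
These are the moments of a single-vector Krylov sequence for $\diagm(\theta_e)$, and we decode them by Prony's method, as in~\cite{BT}. We have $[g_{i+j}]_{0\le i,j<\lambda}=\van^{\T}\diagm(\gamma_e)\van$, where $\van$ is the $|C_{st}|\times\lambda$ Vandermonde matrix with nodes $\theta_e$, $e\in C_{st}$. By~\eqref{eq:gamma}, this Hankel matrix is invertible if and only if $|C_{st}|=\lambda$. If it is singular, the round reports nothing for this pair. Otherwise, the system
\[
\sum_{j<\lambda}g_{i+j}z_j=-g_{i+\lambda},\qquad 0\le i<\lambda,
\]
has a unique solution, given by $x^{\lambda}+\sum_{j<\lambda}z_jx^j=\prod_{e\in C_{st}}(x-\theta_e)$. The roots of this polynomial identify the minimum cut $C_{st}$. With high probability, every pair receives a cut in some round.

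\emph{Cost.} We have $L=\sorder(k^2)$ and $\hat k=\sorder(k^3)$. The matrix $A^{(j)}$ has order $2\hat kn$ and can be applied to a vector with $\sorder(Lm+\hat kn)$ operations. It contains a uniformly random diagonal summand, so \cref{lem:sep} applies to it. By \cref{cor:columns}, with blocks of size $2\hat k$, the required columns for all $s$ and $j$ cost
\[
\sorder\big(k(\hat kLmn+\hat k^{\omega}n^2)\big)=\sorder(k^6mn+k^{3\omega+1}n^2)\le\sorder(k^{3\omega+1}mn).
\]
Alternatively, form $A$ and $A'$ explicitly, using $\order(\hat k^{\omega})$ operations for each of the $m\le n^2$ edges of $G$, and invert all $sI-A^{(j)}$ for the single value $s=1$. This costs $\sorder(k^{3\omega+1}n^{\omega})$. The argument above remains valid with this common shift, because \cref{thm:rank} holds for every fixed shift. In either case, the remaining work per pair is $\sorder(\hat k^{\omega}+k\hat k^2)$. This proves the first bound.

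For the second bound, choose $k=\lceil m^{1/(3\omega+3)}\rceil$, use $n\le2m$, and treat the at most $(2m/k)^2$ remaining pairs by maximum flows, as in the proof of \cref{thm:all}.
\end{proof}

\begin{remark}
\Cref{thm:cuts} also yields minimum vertex cuts for all pairs with $(s,t)\notin E$. Replace each vertex $v$ by an edge $(v_{\mathrm{in}},v_{\mathrm{out}})$ and each edge $(a,b)$ by $(a_{\mathrm{out}},b_{\mathrm{in}})$, so that $\nu(s,t)=\lambda(s_{\mathrm{out}},t_{\mathrm{in}})$. Each edge of a minimum $(s_{\mathrm{out}},t_{\mathrm{in}})$-cut has an endpoint that stems from a vertex other than $s$ and $t$. Choosing one such vertex per edge gives a minimum vertex cut.
\end{remark}

\section{Conclusion}
Splitting a large null space by a diagonal perturbation removes the matrix inversion from the algebraic approach to all-pairs connectivity. For thresholds $k=n^{o(1)}$, both the connectivities and the minimum cuts of an arbitrary directed graph can be found within a factor $n^{o(1)}$ of the bound $\min\{mn,n^{\omega}\}$ for transitive closure. Without a threshold, the exponent for the values drops from $\omega$ to $3-2/\omega$. Whether $m^{2+o(1)}$ is attainable remains open. A faster Lanczos step alone would not suffice, because the rank computations for the individual pairs already account for the bound in \cref{thm:all}.

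\begin{thebibliography}{99}
\bibitem{AGIKPTUW} A.~Abboud, L.~Georgiadis, G.~F. Italiano, R.~Krauthgamer, N.~Parotsidis, O.~Trabelsi, P.~Uzna\'nski, and D.~Wolleb-Graf, \emph{Faster algorithms for all-pairs bounded min-cuts}, in Proc. ICALP, 2019; arXiv:1807.05803.
\bibitem{ALPS} A.~Abboud, J.~Li, D.~Panigrahi, and T.~Saranurak, \emph{All-pairs max-flow is no harder than single-pair max-flow: Gomory--Hu trees in almost-linear time}, in Proc. FOCS, 2023.
\bibitem{ACLY} R.~Ahlswede, N.~Cai, S.-Y.~R. Li, and R.~W. Yeung, \emph{Network information flow}, IEEE Trans. Inform. Theory, 46 (2000), pp.~1204--1216.
\bibitem{AJ} S.~Akmal and C.~Jin, \emph{An efficient algorithm for all-pairs bounded edge connectivity}, in Proc. ICALP, 2023; arXiv:2305.02132.
\bibitem{BT} M.~Ben-Or and P.~Tiwari, \emph{A deterministic algorithm for sparse multivariate polynomial interpolation}, in Proc. STOC, 1988.
\bibitem{CK} S.~Casacuberta and R.~Kyng, \emph{Faster sparse matrix inversion and rank computation in finite fields}, in Proc. ITCS, 2022; arXiv:2106.09830.
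\bibitem{CKLPPS} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva, \emph{Maximum flow and minimum-cost flow in almost-linear time}, in Proc. FOCS, 2022, pp.~612--623.
\bibitem{CLL} H.~Y. Cheung, L.~C. Lau, and K.~M. Leung, \emph{Graph connectivities, network coding, and expander graphs}, SIAM J. Comput., 42 (2013), pp.~733--751; preliminary version in Proc. FOCS, 2011.
\bibitem{Coppersmith} D.~Coppersmith, \emph{Solving homogeneous linear equations over GF(2) via block Wiedemann algorithm}, Math. Comp., 62 (1994), pp.~333--350.
\bibitem{DS} B.~N. Datta and Y.~Saad, \emph{Arnoldi methods for large Sylvester-like observer matrix equations, and an associated algorithm for partial spectrum assignment}, Linear Algebra Appl., 154--156 (1991), pp.~225--244.
\bibitem{diGravina} F.~di Gravina, \emph{Faster deterministic batched range mode}, arXiv:2610.24273, 2026.
\bibitem{EGGSV} W.~Eberly, M.~Giesbrecht, P.~Giorgi, A.~Storjohann, and G.~Villard, \emph{Faster inversion and other black box matrix computations using efficient block projections}, in Proc. ISSAC, 2007; arXiv:cs/0701188.
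\bibitem{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern Computer Algebra}, 3rd ed., Cambridge University Press, 2013.
\bibitem{GGIPU} L.~Georgiadis, D.~Graf, G.~F. Italiano, N.~Parotsidis, and P.~Uzna\'nski, \emph{All-pairs 2-reachability in $O(n^{\omega}\log n)$ time}, in Proc. ICALP, 2017.
\bibitem{IMH} O.~H. Ibarra, S.~Moran, and R.~Hui, \emph{A generalization of the fast LUP matrix decomposition algorithm and applications}, J. Algorithms, 3 (1982), pp.~45--56.
\bibitem{Kaltofen} E.~Kaltofen, \emph{Analysis of Coppersmith's block Wiedemann algorithm for the parallel solution of sparse linear systems}, Math. Comp., 64 (1995), pp.~777--806.
\bibitem{KS} D.~Kressner and N.~Shao, \emph{On a randomized small-block Lanczos method for large-scale null space computations}, arXiv:2407.04634, 2024.
\bibitem{Lindstrom} B.~Lindstr\"om, \emph{On the vector representations of induced matroids}, Bull. London Math. Soc., 5 (1973), pp.~85--90.
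\bibitem{Mason} J.~H. Mason, \emph{On a class of matroids arising from paths in graphs}, Proc. London Math. Soc. (3), 25 (1972), pp.~55--74.
\bibitem{MMM} R.~A. Meyer, C.~Musco, and C.~Musco, \emph{On the unreasonable effectiveness of single vector Krylov methods for low-rank approximation}, in Proc. SODA, 2024.
\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani, \emph{Matching is as easy as matrix inversion}, Combinatorica, 7 (1987), pp.~105--113.
\bibitem{OpenAI} OpenAI, \emph{An upper bound of 9/4 for the matrix multiplication exponent}, preprint, github.com/openai/math, 2026.
\bibitem{Pass} R.~Pass, \emph{Matrix multiplication from polynomial packings: A constructive and elementary proof of $\omega\le9/4$}, arXiv:2610.28627, 2026.
\bibitem{TaShma} N.~Ta-Shma, \emph{A simple proof of the isolation lemma}, Electronic Colloquium on Computational Complexity, 2015.
\bibitem{Trabelsi} O.~Trabelsi, \emph{(Almost) ruling out SETH lower bounds for all-pairs max-flow}, arXiv:2304.04667, 2023.
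\bibitem{Wiedemann} D.~H. Wiedemann, \emph{Solving sparse linear equations over finite fields}, IEEE Trans. Inform. Theory, 32 (1986), pp.~54--62.
\end{thebibliography}

\end{document}
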